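\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathsf L}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sc}{\mathscr S}
\newcommand{\Pc}{\mathscr P}
\newcommand{\tO}{\widetilde O}
\newcommand{\hz}{\hat\zeta}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Steady Ricci Solitons on Plane Bundles over Shrinking Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

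\begin{abstract}
We construct complete steady gradient Ricci solitons on every real vector bundle of rank $2$ over every closed shrinking Ricci soliton. They are asymptotic to a circle bundle over a paraboloid, and the shrinking solitons are exactly the metrics that occur as its cross-section. More generally, every noncollapsed ancient Ricci flow of Type I on a closed manifold is a limit of the cross-sections of such steady solitons.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{\bf Introduction}

This article studies steady Ricci solitons on vector bundles by gluing methods. A {\em steady soliton} is a complete metric $G$ together with a vector field $Y$ such that
\begin{equation}\label{steady}
\E(G,Y):=\Lie_YG-2\ric(G)=0,
\end{equation}
where $\Lie$ is the Lie derivative. It is of {\em gradient type} if $Y$ is a gradient. By a {\em shrinker} we mean a closed Riemannian manifold $(N,h)$ on which
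\begin{equation}\label{shrinker}
\ric(h)+\Hess f=\tfrac12h
\end{equation}
for some function $f$. Einstein metrics of positive scalar curvature are shrinkers after scaling.

Extending work of Ivey \cite{Iv}, Buzano, Dancer, Gallaugher and Wang \cite[\S3]{BDGW} found a $d$-parameter family of steady solitons on $\R^2\times N$ when $N$ is a product of $d$ positive Einstein manifolds. At infinity these metrics are modelled on
\begin{equation}\label{model}
dr^2+\alpha^2\eta^2+r\,h,
\end{equation}
where $\alpha$ is a constant, $\eta$ is the angular form and $h$ is the product Einstein metric.

The same model, with $\eta$ a connection form, is relevant to nontrivial bundles. K\"ahler examples appear in \cite{Cao} and \cite{DW}. Stolarski \cite{St}, Appleton \cite{Ap} and Wink \cite{Wi1} treated line bundles over a Fano K\"ahler--Einstein manifold whose Euler class is a rational multiple of $c_1$. Wink \cite{Wi2} extended this to products of such manifolds, with Euler class a rational combination of the first Chern classes of the factors, and Chi \cite{Chi} found further solitons on line bundles. All these constructions reduce to ordinary differential equations, and so need an Einstein base and a special connection. Steady solitons have also been obtained by other methods, see \cite{BM}, \cite{CD} and \cite{Lai}, but we know of no earlier construction over a general shrinker.

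In this paper we remove the hypotheses on both the base and the bundle. We prove that, {\em for any real rank $2$ bundle over a closed manifold $(N,h)$, the total space carries a complete steady gradient soliton asymptotic to \eqref{model} if and only if $h$ is a shrinker} (Theorem \ref{mainthm}). Over a product of $d$ shrinkers, every such bundle carries a $d$-parameter family of non-homothetic solitons (Corollary \ref{family}), which is the parameter count of \cite{BDGW}.

These results follow from a statement about ancient Ricci flows. Each noncollapsed ancient flow of Type I on $N$ gives rise to steady solitons, on any rank $2$ bundle, whose rescaled cross-sections trace out that flow as closely as we please (Theorem \ref{ancient}). No stability or integrability of the asymptotic shrinker is assumed.

The construction has three steps. In \S2 we build an end from the ancient flow. The starting point is the observation of Cabezas-Rivas and Topping \cite[\S5]{CT}, following \cite[\S6]{Per}, that the space-time of a Ricci flow is an approximate steady soliton; compare also Ilmanen's elliptic regularisation \cite{Il}. In \S3 we close the end with a bundle of cigars. The position of their tips is forced by a principal eigenvalue problem on $N$. This resembles the location of interfaces in \cite{PR}, and formal counterparts occur in the theory of black holes in large dimension \cite{ESSTT}, \cite{ES}. In \S4 and \S5 we perturb to an exact solution. As in Fine's adiabatic construction \cite{Fi}, an approximation of high order compensates for the small eigenvalues of the linearised operator.

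The method requires the base to be large compared with the cigar. It therefore does not describe the entire parameter range that is accessible by ODE methods in \cite{BDGW}. We also leave open the case of collapsed or Type II ancient flows.

\section{\bf Generalities on steady solitons}

For a pair $(G,Y)$ put $\D=\Delta_L+\Lie_Y$, where $\Delta_L=\Delta+\cdots$ is the Lichnerowicz Laplacian and $\Delta=\tr\nabla^2$. The first variation of $\E$ in the direction $(u,Z)$ is
\begin{equation}\label{var}
\D u+\Lie_{Z-\mathscr B(u)}G,\qquad \mathscr B(u)=\dv u-\tfrac12\nabla\tr u .
\end{equation}
Following DeTurck \cite{DeT}, let $W(G',G)^k=G'^{ij}(\Gamma'^k_{ij}-\Gamma^k_{ij})$. Then
\begin{equation}\label{deturck}
\E\bigl(G+u,\,Y+W(G+u,G)\bigr)=\E(G,Y)+\D u+Q(u).
\end{equation}
This is an elliptic operator in $u$, and $Q(u)=u*\nabla^2u+\nabla u*\nabla u+\Rm*u*u$, with coefficients depending smoothly on $u$. Writing $\E=\E(G,Y)$, we also have
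\begin{align}
\langle\D u,u\rangle&=\langle\Delta u+\nabla_Yu+2\Rm(u),u\rangle+\langle\E,u\circ u\rangle,\label{pair}\\
\D\ric&=D\ric_G(\E).\label{Dric}
\end{align}
The first identity holds because the skew part of $\nabla Y$ drops out. The second follows from $\Lie_Y\ric=D\ric_G(\Lie_YG)$ and $D\ric_G(2\ric)=-\Delta_L\ric$.

Any zero of \eqref{deturck} is a soliton, whether or not $W$ vanishes. The next lemma will show that our solitons are gradient. It uses a maximum principle for vector fields of the kind employed in \cite{Br}. Throughout, $\chi$ is a cut-off function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\begin{lemma}\label{gradient}
Let $(G,Y)$ be a noncompact steady soliton of bounded geometry, with $Y$ bounded. Let $\phi\ge0$ be a proper function and put $q=(\Delta+Y)\phi-1$. Suppose that $|d\phi|\le2$ and $q\ge-\frac12$, and that at infinity
\[
|Y^\flat-d\phi|\to0,\qquad q=O(\phi^{-\delta}),\qquad |dq|=O(\phi^{-1-\delta})
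\]
for some $\delta\in(0,1)$. Then $Y$ is a gradient.
\end{lemma}

\begin{proof}
The function $\psi=(32+\phi)^{-\delta/2}$ satisfies
\[
(\Delta+Y)\psi\le-\tfrac\delta8(32+\phi)^{-1-\delta/2}.
\]
Let $\chi_S=\chi(\phi/S)$. Solving Dirichlet problems on an exhaustion, with multiples of $\psi$ as barriers, we find $f_S\to0$ with $(\Delta+Y)f_S=-(1-\chi_S)q$. Interior estimates give $df_S\to0$ at infinity.

On $1$-forms we have $\D=\Delta-\ric+\Lie_Y$, and $\D\,df=d(\Delta f+Yf)$. The contracted Bianchi identity and \eqref{steady} give $\Delta Y=-\ric(Y)$. Since $\Lie_YY^\flat=2\ric(Y)$, it follows that $\D Y^\flat=0$. Hence $\xi=Y^\flat-d(\phi+f_S)$ tends to zero at infinity and
\[
|\D\xi|=|d(\chi_Sq)|\le CS^{-\delta/2}(32+\phi)^{-1-\delta/2}.
\]
The symmetric part of $\nabla Y$ is $\ric$, so $(\Delta+Y)|\xi|\ge-|\D\xi|$ where $\xi\ne0$. The maximum principle yields $|\xi|\le C'S^{-\delta/2}\psi$. Letting $S\to\infty$, we see that $Y^\flat$ integrates to zero over every loop.
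\end{proof}

We normalise Hamilton's cigar as
\[
g_c=dt^2+4\tanh^2(t/2)\,d\theta^2,\qquad\phi=2\log\cosh(t/2).
\]
From now on $\phi$ denotes this function of $t$. The scalar curvature is $R_c=e^{-\phi}=\Delta\phi=1-|\nabla\phi|^2$, and the Ricci tensor is
\[
\zeta=\tfrac12e^{-\phi}g_c=\Hess\phi .
\]
Consider symmetric $2$-tensors on $(\R^2,g_c)\times\R^n$ that are invariant under translations of $\R^n$. We call the $\R^2$ directions {\em vertical} and write $\tr_v$ for the trace over them. On such tensors $\D$ becomes
\[
\D_0=\Delta+\nabla_{\nabla\phi}+2\Rm_c .
\]
It preserves the vertical, mixed and horizontal blocks, and is symmetric for $(u,v)=\int_{\R^2}\langle u,v\rangle e^\phi\,dA$.

Let $\Pc$ be the space of tensors all of whose derivatives grow at most polynomially in $t$. Let $\Sc$ consist of those whose derivatives are all $O(t^{-k}e^{-t/2})$ for every $k$. Then $\zeta\in\Sc$, and products of elements of $\Pc$ and $\Sc$ lie in $\Sc$. Fix a rotationally symmetric vertical tensor $\hz$ supported in $t\le1$ with $(\hz,\zeta)=1$.

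\begin{lemma}\label{cigar}
The operator $-\D_0$ is nonnegative on $L^2(e^\phi)$, and $0$ is an isolated simple eigenvalue, with eigentensor $\zeta$. For $F\in\Sc$ there is a unique $v\in\Sc$ with
\[
\D_0v+F=(F,\zeta)\,\hz,\qquad(v,\zeta)=0 .
\]
\end{lemma}

\begin{proof}
Conjugation by $e^{\phi/2}$ turns $-\D_0$ into
\begin{equation}\label{schr}
-\Delta+\tfrac14(1+R_c)-2\Rm_c .
\end{equation}
Now $2\Rm_c$ acts as $R_c$ on multiples of $g_c$, as $-R_c$ on trace-free vertical tensors, and as $0$ on the other blocks. So \eqref{schr} is at least $\frac14$ except on multiples of $g_c$, where it is the scalar operator $-\Delta+\frac14-\frac34R_c$. This has essential spectrum in $[\frac14,\infty)$ and annihilates the positive $L^2$ function $e^{-\phi/2}$. The first statement follows.

If $\Pi$ is the projection onto $\zeta$, then $\D_0-\Pi:H^{j+2}(e^\phi)\to H^j(e^\phi)$ is invertible. Conjugation by $(1+\phi/A)^k$ changes it by an operator of small norm when $A$ is large. So its inverse preserves $\Sc$, and we apply this inverse to $(F,\zeta)\hz-F$.
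\end{proof}

For the rest of the paper $N$ is a closed connected $n$-manifold with local coordinates $y^i$, and $M$ is the total space of a Euclidean rank $2$ bundle over $N$. We let $t$ be the length function on the fibres, $P$ the unit circle bundle and $\eta$ a connection form on $P$. Horizontal lifts carry a superscript $H$.

All tensors will be {\em invariant}, that is, preserved by the rotations of the fibres. If the bundle is not orientable, these rotations are defined locally over $N$ and $\eta$ takes values in the orientation line bundle. The arguments are unaffected.

\section{\bf Ends modelled on ancient flows}

We write an ancient flow in reversed time, as a solution of $\partial_sg=2\ric(g)$ for $s\ge0$. It extends to slightly negative $s$. Put $\tau=\log(1+s)$, and let $\psi_\tau$ be the flow of a time-dependent vector field $V_\tau$, with $\psi_0={\rm id}$. If $g(s)=e^\tau\psi_\tau^*\gamma_\tau$, then
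\begin{equation}\label{rescaled}
\partial_\tau\gamma=2\ric(\gamma)-\gamma-\Lie_V\gamma .
\end{equation}
We call the flow {\em admissible} if, after pulling $g$ back by a fixed diffeomorphism, $V$ can be chosen with the following properties. All derivatives of $(\gamma,V)$ in $(\tau,y)$ are bounded, and $(\gamma_\tau,V_\tau)$ converges as $\tau\to\infty$ to $(h,-\nabla f)$, where $(h,f)$ solves \eqref{shrinker}. Cutting off $V$ changes $\psi_\tau$, for large $\tau$, only by a fixed diffeomorphism. We may therefore assume that $V_\tau=0$ for $\tau\le1$.

\begin{rmk}\label{typeI}
The self-similar flow of a shrinker is clearly admissible. So is every ancient flow on $N$ which is noncollapsed at all scales and of Type I, meaning $|\Rm|\le C/s$. Indeed, Hamilton's distance estimate \cite[\S17]{Ha} bounds the diameter by $C\sqrt s$ for large $s$, so $s^{-1}g(s)$ subconverges smoothly to a metric on $N$. Chan, Ma and Zhang \cite[Theorems 1.6, 1.8 and Corollary 1.3]{CMZ} prove that in this situation the limit is a shrinker $h$. They also prove that the solution of \eqref{rescaled} with $V=-\nabla f_\gamma$ converges to $h$, where $f_\gamma$ minimises Perelman's functional $\mathcal W(\gamma,\cdot,1)$. The convergence holds in every $C^k$, see \cite[Proposition 2.1]{Li}. As $f_\gamma$ depends smoothly on $\gamma$ near $h$ \cite{SW}, the $\tau$-derivatives are bounded too.
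\end{rmk}

Fix an admissible flow, defined for $\tau\ge\tau_0$ with $\tau_0<0$. For use in \S6 we allow it to depend smoothly on a parameter $\lambda$ in a closed ball. We then require that $(h,f)$ is fixed, the convergence is uniform, and the bounds on derivatives include those in $\lambda$. The constructions of this section and the next are smooth in $\lambda$.

Let $\sigma>0$ be small and $\ell$ close to $2$. On $[\tau_0,\infty)\times P$ set
\[
r=\sigma^{-2}e^\tau,\qquad t=r-\sigma^{-2},\qquad\mu=r^{-1/2}=\sigma e^{-\tau/2},
\]
so that $s=\sigma^2t$. Our first approximation is
\[
G_0=dr^2+\ell^2\eta^2+r\,\gamma_{ij}(dy^i-V^id\tau)(dy^j-V^jd\tau),\qquad X=\partial_r+r^{-1}V^H .
\]
We record tensors by their components in the frame
\[
e_r=X=\mu^2(\partial_\tau+V^H),\qquad e_\theta=\ell^{-1}\partial_\theta,\qquad e_i=\mu\,\partial_i^H ,
\]
in which $G_0={\rm diag}(1,1,\gamma)$. We have $e_r\mu=-\mu^3/2$, and the nonzero brackets are
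\begin{align*}
[e_r,e_i]&=-\mu^2\bigl(\tfrac12e_i+\partial_iV^je_j\bigr)-\mu^3\ell\,d\eta(V,\partial_i)\,e_\theta,\\
[e_i,e_j]&=-\mu^2\ell\,d\eta(\partial_i,\partial_j)\,e_\theta .
\end{align*}
Thus each frame derivative or structure function carries a factor $\mu$, and $\Lie_X$ carries $\mu^2$. Koszul's formula gives
\[
\E\bigl(G_0+k,\,X+W(G_0+k,G_0)\bigr)=\mu^2\mathcal F(\mu,k).
\]
Here $\mathcal F$ is smooth in $\mu$ and in the $2$-jet of $k$ with respect to $(\tau,y)$. It is polynomial in $\ell$, and its coefficients have bounded derivatives.

Equation \eqref{rescaled} says that $\mathcal F(0,0)=0$. By \eqref{deturck}, $D_k\mathcal F(0,0)=\partial_\tau+\mathcal A_\tau$, where
\[
\mathcal A_\tau=\Delta_L^{\gamma_\tau}+\Lie_{V_\tau}+\tfrac i2
\]
on the block with $i$ horizontal indices, regarded as an $i$-tensor on $N$. Changing the sign of $\mu$ amounts to changing the sign of the horizontal frame vectors. Hence $\partial_\mu\mathcal F(0,0)$ lies in the block $i=1$.

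The limit $\mathcal A_\infty$ is self-adjoint on $L^2(N,e^{-f}dV_h)$, with discrete spectrum. Let $\mathcal H_\delta$ be the space of $k$ such that $e^{\delta\tau}k$ and all its derivatives lie in $L^2([\tau_0,\infty)\times N)$.

\begin{lemma}\label{parabolic}
If $\delta$ is not an eigenvalue of $\mathcal A_\infty$, then $\partial_\tau+\mathcal A_\tau$ has a linear right inverse on $\mathcal H_\delta$ which preserves the blocks.
\end{lemma}

\begin{proof}
Expand in eigentensors and take the Fourier transform in $\tau$. This shows that on $\R\times N$ the operator $\partial_\tau+\mathcal A_\infty-\delta$ is an isomorphism from $\{k:k,\partial_\tau k,\nabla^2k\in L^2\}$ onto $L^2$. It remains so after adding $\chi(\tau-\tau_1)(\mathcal A_\tau-\mathcal A_\infty)$ with $\tau_1$ large. Conjugating by $e^{\delta\tau}$, we can solve our equation for $\tau\ge\tau_1+2$.

The equation is parabolic in the direction of decreasing $\tau$, so the solution extends to $\tau_0$. Local parabolic estimates, summed over unit intervals, bound the higher derivatives.
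\end{proof}

Fix $\delta\in(0,\frac12)$ such that no positive integer multiple of $\delta$ is an eigenvalue of $\mathcal A_\infty$.

\begin{prop}\label{outer}
There are $k_j\in\mathcal H_{j\delta}$ $(j\ge1)$, independent of $\sigma$ and polynomial in $\ell$, with $k_1$ in the block $i=1$, such that for each $J$ the pair
\[
G^{\rm out}=G_0+\sum_{j=1}^J\sigma^jk_j,\qquad Y^{\rm out}=X+W(G^{\rm out},G_0)
\]
satisfies $\E(G^{\rm out},Y^{\rm out})=O\bigl(\mu^2(\sigma e^{-\delta\tau})^{J+1}\bigr)$, together with all derivatives in $(\tau,y,\ell)$.
\end{prop}

\begin{proof}
The coefficient of $\sigma^j$ in $\mathcal F(\sigma e^{-\tau/2},\sum\sigma^ik_i)$ is $(\partial_\tau+\mathcal A_\tau)k_j+F_j$. Each term of $F_j$ is a bounded coefficient times $e^{-i\tau/2}$ times derivatives of earlier tensors $k_{j_1},\dots,k_{j_l}$, where $i+j_1+\dots+j_l=j$. Since $\delta<\frac12$ we have $F_j\in\mathcal H_{j\delta}$, and Lemma \ref{parabolic} provides $k_j$.

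For the remainder, put $x=\sigma e^{-\delta\tau}$. Then $\mu/x$ and $\sigma^jk_j/x^j$ have bounded derivatives, and we apply Taylor's theorem in $x$.
\end{proof}

\section{\bf Closing the end with cigars}

We first work with formal power series in $\sigma$ at fixed $t$, taking $J=\infty$. Write $g=g(0)$ and $\ell=2(1+\sigma^2\kappa)$. Orders refer to frame components, with horizontal frame $\sigma\partial_i^H$. Thus a $1$-form pulled back from $N$ has order $\sigma$, and $\sigma^{-2}g$ has order $1$.

Since $V=0$ near $\tau=0$, there we have $G_0=dt^2+\ell^2\eta^2+\sigma^{-2}g(\sigma^2t)$. Moreover $\sigma k_1=2\,dt\cdot\beta+4\,\eta\cdot\beta'+O(\sigma^3)$ for some $1$-forms $\beta,\beta'$ on $N$. From now on horizontal lifts refer to the connection $\eta_0=\eta+\frac12\beta'$. Completing squares gives
\begin{equation}\label{outexp}
\begin{aligned}
G^{\rm out}&=(dt+\beta)^2+4\eta_0^2+\sigma^{-2}g+2t\ric(g)+\sigma^2(K+8\kappa\eta_0^2)+O(\sigma^3),\\
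Y^{\rm out}&=\partial_t+\sigma^2W_2+O(\sigma^3),
\end{aligned}
\end{equation}
where the components of $K$ and $W_2$ do not depend on $t$ or $\kappa$.

The tips of the cigars will be placed along the graph $t=a(y)$ of a function $a$ on $N$. Put $b=da+\beta$, let $B$ be the $g$-dual vector field, and let ${\rm Fl}$ be the flow of $B^H$ on $P$. For $x\in P$ lying over $y$, define
\begin{equation}\label{Psi}
\Psi(t,x)=\bigl(t+a(y),\ {\rm Fl}_{-\sigma^2t}(x)\bigr).
\end{equation}
We shall use the two models
\begin{align*}
G^{\rm cyl}&=dt^2+4\eta_0^2+\sigma^{-2}g,&Y^{\rm cyl}&=\partial_t+\sigma^2B^H,\\
G^{\rm cig}&=dt^2+4\tanh^2(t/2)\,\eta_0^2+\sigma^{-2}g,&Y^{\rm cig}&=\tanh(t/2)\,\partial_t+\sigma^2B^H .
\end{align*}
The second is smooth on $M$.

\begin{lemma}\label{pullback}
The expansions
\[
\Psi^*G^{\rm out}=G^{\rm cyl}+\sigma^2H+O(\sigma^3),\qquad\Psi^*Y^{\rm out}=Y^{\rm cyl}+\sigma^2Z+O(\sigma^3)
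\]
hold, with all coefficients polynomial in $t$, $\kappa$ and the jets of $a$. The vertical block of $H$ and the component $Z^t$ are independent of $t$, and
\begin{equation}\label{flux}
\tr_vH+2Z^t+\partial_t\tr H=2\kappa-2\dv b-|b|^2+U,
\end{equation}
where $U\in C^\infty(N)$ does not depend on $a$ or $\kappa$.
\end{lemma}

\begin{proof}
The polynomial dependence comes from Taylor expansion in $\sigma^2t$, $\sigma^2a$ and $\sigma^2\kappa$. Modulo $O(\sigma^3)$ we have $\Psi^*\eta_0=\eta_0$ and
\begin{align*}
\Psi^*(dt+\beta)&=dt+b-\sigma^2\langle\beta,b\rangle\,dt,\\
\Psi^*(\sigma^{-2}g)&=\sigma^{-2}g-2\,dt\cdot b+\sigma^2|b|^2dt^2-t\,\Lie_Bg,\\
\Psi^*\partial_t&=(1-\sigma^2\langle da,b\rangle)\,\partial_t+\sigma^2B^H .
\end{align*}
On substituting in \eqref{outexp}, the terms $dt\cdot b$ of order $\sigma$ cancel. At order $\sigma^2$ we find
\begin{gather*}
\tr_vH=|b|^2-2\langle\beta,b\rangle+2\kappa+\tr_vK,\qquad Z^t=-\langle da,b\rangle+W_2^t,\\
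\partial_t\tr H=2R_g-2\dv b .
\end{gather*}
This gives \eqref{flux} with $U=2R_g+\tr_vK+2W_2^t$.
\end{proof}

On $M$ we now define
\[
G^1=G^{\rm cig}+\chi(t)(\Psi^*G^{\rm out}-G^{\rm cyl}),\qquad Y^1=Y^{\rm cig}+\chi(t)(\Psi^*Y^{\rm out}-Y^{\rm cyl}).
\]
We use $\Pc$ and $\Sc$ also for tensors on $M$ whose frame components, with all their $y$-derivatives, lie in these classes on the fibres, uniformly in $y$. In frame components $\E$ and $W$ depend smoothly on $\sigma$. At $\sigma=0$ they are the corresponding operators on $\R^2\times\R^n$, with $y$ as a parameter.

\begin{lemma}\label{inner}
There are formal series $v=\sum_{j\ge2}\sigma^jv_j$ and $c=\sum_{j\ge2}\sigma^jc_j$, with $v_j\in\Sc$ and $c_j\in C^\infty(N)$ polynomial in $\kappa$ and the jets of $a$, such that
\[
\E\bigl(G^1+v,\,Y^1+W(G^1+v,G^1)\bigr)=c\,\hz .
\]
Moreover $c_2=2\pi\,(2\kappa-2\dv b-|b|^2+U)$.
\end{lemma}

\begin{proof}
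For $t\ge2$ the pair $(G^1,Y^1)$ differs from the formal solution $\Psi^*(G^{\rm out},Y^{\rm out})$ by terms in $\Sc$. So every coefficient $\E_j$ of $\E(G^1,Y^1)$ lies in $\Sc$.

The metric $G^{\rm cig}$ is a Riemannian submersion with totally geodesic fibres and O'Neill tensor $O(\sigma^2)$. The flow of $B^H$ maps fibres isometrically to fibres. Hence $\E(G^{\rm cig},Y^{\rm cig})$ is $O(\sigma^2)$, and its vertical block is $O(\sigma^4)$. In particular $\E_0=\E_1=0$.

By \eqref{deturck}, the equation at order $\sigma^j$ reads $\D_0v_j+F_j=c_j\hz$, where $F_j\in\Sc$ is determined by $(G^1,Y^1)$ and the earlier $v_i$. Lemma \ref{cigar} solves it on each fibre, with $c_j=(F_j,\zeta)$. The solution operator is the same on every fibre. It therefore preserves smoothness in $y$ and polynomial dependence on the data.

It remains to compute $c_2=(\E_2,\zeta)=\frac12\int\tr_v\E_2\,dA$. Put $\xi=\tr_v(\chi H)$. Since $\Delta\phi=R_c$, we have $\tr_v\D_0(\chi H)=\dv(\nabla\xi+\xi\nabla\phi)$ on the cigar. So \eqref{var} gives
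\[
\tr_v\E_2=\dv\bigl(\nabla\xi+\xi\nabla\phi+2\chi Z-2\mathscr B(\chi H)\bigr),
\]
where we take vertical parts of the vector fields. As $t\to\infty$, the $\partial_t$-component of the bracket tends to the left side of \eqref{flux}, and the length of the circles tends to $4\pi$. The divergence theorem completes the proof.
\end{proof}

Next we choose $a$ and $\kappa$. We leave a small constant error $\sigma^4z$, which will cancel a one-dimensional obstruction in \S5.

\begin{lemma}\label{balance}
There are formal series $a=\sum_{j\ge0}\sigma^ja_j$ and $\kappa=\sum_{j\ge0}\sigma^j\kappa_j$, with coefficients polynomial in a real parameter $z$, for which $c=\sigma^4z$. The terms $a_0,\kappa_0$ do not depend on $z$.
\end{lemma}

\begin{proof}
With $a_0=2\log\psi$, the equation $c_2=0$ becomes
\[
-4\Delta\psi-4\langle\beta,d\psi\rangle+(U-2\dv\beta-|\beta|^2)\psi=-2\kappa_0\psi .
\]
By the Krein--Rutman theorem, the operator on the left has a simple real eigenvalue with a positive eigenfunction. This determines $\kappa_0$, and $a_0$ up to a constant.

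Let $B_0$ be dual to $da_0+\beta$. At order $\sigma^{j+2}$, $j\ge1$, we must prescribe $\Delta a_j+B_0a_j-\kappa_j$ in terms of earlier coefficients. The principal eigenvalue of $\Delta+B_0$ is $0$, so its cokernel is spanned by a function $m$ with
\begin{equation}\label{density}
m>0,\qquad\dv(mB_0-\nabla m)=0,\qquad\textstyle\int_Nm\,dV_g=1 .
\end{equation}
Hence there is exactly one $\kappa_j$ for which we can solve for $a_j$. We normalise each $a_j$ to have mean zero.
\end{proof}

We now truncate the series for $k$, $a$, $\kappa$ and $v$ at order $J$, where $J\ge4$ and $J\delta\ge1$. We make $\Psi$ global by multiplying both $a$ and the flow time in \eqref{Psi} by $1-\chi(2\sigma^2t)$. For small $\sigma$ this is a diffeomorphism onto $\{t\ge a\}$, equal to the identity where $\sigma^2t\ge1$.

Let $(G,Y)$ be the convex combination of $\bigl(G^1+v,\,Y^1+W(G^1+v,G^1)\bigr)$ and $\Psi^*(G^{\rm out},Y^{\rm out})$ in which the latter has weight $\chi(\sigma^{1/2}t)$. For $t\ge2$ it differs from $\Psi^*(G^{\rm out},Y^{\rm out})$ by $O(e^{-t/2})$, and for $t\ge2\sigma^{-1/2}$ they agree.

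\begin{prop}\label{approx}
For $|z|\le1$ and small $\sigma$, the metric $G$ is complete, with uniformly bounded geometry, and $Y$ has uniformly bounded derivatives. We have
\[
\E(G,Y)=\sigma^4z\,\hz+\E',\qquad|\nabla^j\E'|\le C_j\,\sigma^J(1+\sigma^2t)^{-J\delta}.
\]
The derivatives of $\E'$ in $(z,\lambda)$ obey the same bounds, and those of $G$ and $Y$ are uniformly bounded in each $C^j$.
\end{prop}

\begin{proof}
The statements about $G$ and $Y$ follow from their expressions in the frames above, as the circles have length close to $4\pi$ for large $t$.

Truncation does not alter the Taylor coefficients of $\E$ up to order $J$, which gives the estimate for $t\le2$. For $2\le t\le\sigma^{-1/2}$, consider $\E(G,Y)-\Psi^*\E(G^{\rm out},Y^{\rm out})$. It is a smooth function of $\sigma$, $\sigma^2t$, $y$, the parameters, and the jets of finitely many elements of $\Sc$, and it vanishes when these jets do. Its Taylor remainder in $\sigma$ is therefore bounded by $C\sigma^{J+1}t^{J+1}e^{-t/2}$. For $t\ge\sigma^{-1/2}$ the same difference is $O(e^{-t/2})$, and it vanishes beyond $2\sigma^{-1/2}$. Now apply Proposition \ref{outer}. The same argument applies to derivatives.
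\end{proof}

\section{\bf The linearised equation}

We now invert the operator $\D$ of $(G,Y)$ modulo $\hz$. Constants $C,c_*>0$ are independent of $\sigma$, $z$ and $\lambda$, and $\sigma$ is taken small after all other choices. Put $T=16|\log\sigma|$, and write $\tO(\sigma^j)$ for $O(\sigma^jT^C)$. On $M$ we set $\mu=(\sigma^{-2}+t)^{-1/2}$.

Given $\Lambda\ge3$, choose a smooth $p(t)$ with $\Lambda\mu^2\le p\le1$, equal to $1$ for $t\le T$ and to $\Lambda\mu^2$ for $t\ge T+1$. With $m$ as in \eqref{density}, define
\[
2\omega=\log m+\int_0^tp\,\phi'\,dt .
\]
Then $e^{2\omega}=me^\phi$ for $t\le T$, and
\begin{equation}\label{weight}
c_*(1+\sigma^2t)^{\Lambda/2}\le e^\omega\le C\sigma^{-8}(1+\sigma^2t)^{\Lambda/2}.
\end{equation}
For $u$ of compact support and $w=e^\omega u$, let $\Q(w)=-\int\langle\D u,u\rangle e^{2\omega}$. Integrating by parts in \eqref{pair} gives
\begin{equation}\label{form}
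\Q(w)=\int|\nabla w|^2+\bigl(Y\omega-|\nabla\omega|^2+\tfrac12\dv Y\bigr)|w|^2-2\langle\Rm(w),w\rangle-\langle\E,w\circ w\rangle .
\end{equation}
We write $\Q(\cdot,\cdot)$ for the associated symmetric bilinear form. Let $Y_\omega=Y-2\nabla\omega$. If $\xi$ is a function and $\xi u$ has compact support, another integration by parts gives
\begin{equation}\label{product}
\Q(\xi e^\omega u)=\int\bigl(|\nabla\xi|^2-\xi\,Y_\omega\xi\bigr)|u|^2e^{2\omega}-\int\xi^2\langle\D u,u\rangle e^{2\omega}.
\end{equation}

\begin{lemma}\label{far}
There is $\Lambda_0\ge3$, independent of $J$, such that for $\Lambda\ge\Lambda_0$ the terms of order zero in \eqref{form} are at least $\frac18p|w|^2$ on $\{t\ge T/2\}$.
\end{lemma}

\begin{proof}
In this region $(G,Y)$ differs from $\Psi^*(G^{\rm out},Y^{\rm out})$ by $o(\mu^2)$ as $\sigma\to0$. So $Y\phi$ and $|\nabla\phi|$ are $1+o(1)$. The quantities $\Rm$, $\E$, $\dv Y=R+\frac12\tr\E$, $Y\log m$ and $|\nabla\log m|^2$ are all $O(\mu^2)$. For small $\sigma$ the implied constants depend only on the flow, $B_0$ and $m$, since all other terms of our series carry extra powers of $\sigma$.

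The terms in question are thus at least $\bigl(\frac12p-\frac14p^2-o(1)p-C_0\mu^2\bigr)|w|^2$, with $C_0$ independent of $J$ and $\Lambda$. Take $\Lambda_0=20C_0+3$.
\end{proof}

Assume $\Lambda\ge\Lambda_0$, and let $I(u)=\int\langle u,\hz\rangle e^{2\omega}$.

\begin{prop}\label{coercive}
If $u$ has compact support and $I(u)=0$, then $w=e^\omega u$ satisfies $\Q(w)\ge c_*\int\mu^2|w|^2$.
\end{prop}

\begin{proof}
On $\{t\le T\}$ we have $(G,Y)=(G^{\rm cig},Y^{\rm cig})+\tO(\sigma^2)$, with derivatives. Up to $\tO(\sigma^2)$, the connection of $G$ acts on frame components by the cigar connection vertically and by $\sigma\nabla^g$ horizontally. To the same accuracy, the terms of order zero in \eqref{form} are those of \eqref{schr}.

Let $\Q_0$ be the form obtained by integrating the fibrewise form of \eqref{schr}, plus $\sigma^2|\nabla^gw|^2$, with respect to $G^{\rm cig}$. If $w_1$ is supported in $\{t\le T\}$, it follows that
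\begin{equation}\label{compare}
|(\Q-\Q_0)(w_1,w_2)|\le\tO(\sigma^2)\,\|w_1\|_{H^1}\|w_2\|_{H^1(t\le T)} .
\end{equation}

Choose functions $\chi_1,\chi_2$ of $t$ with $\chi_1^2+\chi_2^2=1$ and derivatives $O(1/T)$, such that $\chi_1=1$ for $t\le T/2$ and $\chi_1=0$ for $t\ge T$. Put $w_c=\chi_1e^{\phi/2}\zeta$, and decompose
\[
w=w_0+w',\qquad w_0=\xi\sqrt m\,w_c=\xi e^\omega\chi_1\zeta,
\]
where $\xi$ is a function on $N$ and $w'$ is orthogonal to $w_c$ in $L^2(dA)$ on each fibre. We use the norms
\[
\mathcal N^2=\int_M|\nabla w'|^2+p|w'|^2,\qquad\|\xi\|^2=\sigma^{-n}\int_N\xi^2m\,dV_g,
\]
and define $\|d\xi\|$ in the same way, using $|d\xi|_g$. We estimate the three parts of $\Q(w)$ in turn.

First, $\chi_1w'$ is fibrewise orthogonal to $e^{\phi/2}\zeta$. Lemma \ref{cigar} and \eqref{compare} give $\Q(\chi_1w')\ge c_*\|\chi_1w'\|_{H^1}^2$, while Lemma \ref{far} applies to $\chi_2w'$. Since
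\[
\Q(w')=\Q(\chi_1w')+\Q(\chi_2w')-\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)|w'|^2
\]
and the last integral is $O(T^{-2})\mathcal N^2$, we obtain
\begin{equation}\label{est1}
\Q(w')\ge c_*\mathcal N^2 .
\end{equation}

Secondly, the horizontal part of $\Q_0(w_0,w')$ vanishes, as we see by differentiating the orthogonality condition in $y$. The operator \eqref{schr} sends $w_c$ to a tensor of fibrewise $L^2$ norm $O(e^{-T/4})=O(\sigma^4)$. By \eqref{compare},
\begin{equation}\label{est2}
|\Q(w_0,w')|\le\tO(\sigma^2)\,(\|\xi\|+\sigma\|d\xi\|)\,\mathcal N .
\end{equation}

For $\Q(w_0)$ the comparison \eqref{compare} is too crude, and we use \eqref{product} with $u=\chi_1\zeta$. The push-forward to $N$ of the measure $|\chi_1\zeta|^2e^{2\omega}dV_G$ is $((\zeta,\zeta)+\tO(\sigma^2))\,\sigma^{-n}m\,dV_g$. Also
\[
Y_\omega\xi=\sigma^2(B_0-\nabla^g\log m)\,\xi+\tO(\sigma^3)|d\xi|_g .
\]
By \eqref{density} the leading term contributes nothing to the integral of $\xi\,Y_\omega\xi$. So the first integral in \eqref{product} is at least $c_*\sigma^2\|d\xi\|^2-\tO(\sigma^3)\|\xi\|\|d\xi\|$.

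To treat the second integral, expand $\ric(G)=\zeta+\sigma^2\rho+\tO(\sigma^3)$ on $\{t\le T\}$, with $\rho\in\Pc$. Modulo $\Sc$, the tensor $\rho$ is the corresponding coefficient of $\Psi^*\ric(G^{\rm out})=\ric(g)+O(\sigma^3)$, which is horizontal. So the vertical block of $\rho$ lies in $\Sc$, and integration by parts gives $(\D_0\rho,\zeta)=0$ on each fibre.

As $\E=O(\sigma^4)$, equation \eqref{Dric} shows that
\[
\D\zeta=-\sigma^2\D_0\rho+\tO(\sigma^3).
\]
The cut-off $\chi_1$ causes errors $O(e^{-T/4})$ in the fibre integrals. Hence the second integral in \eqref{product} is $\tO(\sigma^3)\|\xi\|^2$. Together with \eqref{est1} and \eqref{est2}, this gives
\[
\Q(w)\ge c_*\bigl(\mathcal N^2+\sigma^2\|d\xi\|^2\bigr)-\tO(\sigma^3)\|\xi\|^2 .
\]

Finally, $I(u)=0$ and $(\hz,\zeta)=1$ imply that the mean $\bar\xi=\int_N\xi m\,dV_g$ satisfies $\|\bar\xi\|\le C(\mathcal N+\sigma^2\|\xi\|)$. The Poincar\'e inequality on $N$ yields $\|\xi\|\le C(\|d\xi\|+\mathcal N)$. Thus $\Q(w)\ge c_*(\mathcal N^2+\sigma^2\|\xi\|^2)$. This proves the claim, because $\mu^2\le p$ and $\mu\le\sigma$.
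\end{proof}

Let $\nu=n+8$, and define
\[
\|u\|_+=\sum_{j\le\nu+2}\|\mu e^\omega\nabla^ju\|_{L^2},\qquad\|F\|_-=\sum_{j\le\nu}\|\mu^{-1}e^\omega\nabla^jF\|_{L^2}.
\]

\begin{prop}\label{inverse}
If $\|F\|_-<\infty$, there are a unique $u$ with $\|u\|_+<\infty$ and a unique $e\in\R$ such that $\D u=F+e\hz$ and $I(u)=0$. They satisfy
\[
\|u\|_++\sigma|e|\,\|\hz\|_{L^2}\le C\|F\|_- .
\]
\end{prop}

\begin{proof}
By Proposition \ref{coercive} and \eqref{form}, $\Q$ is coercive on the invariant tensors in $H^1_0(\{t<S\})$ with $I(u)=0$. The Lax--Milgram theorem gives a solution $(u,e)$ on this domain. It is enough to use invariant test tensors, by averaging.

Testing with $u$ gives $\|\mu e^\omega u\|_{L^2}\le C\|F\|_-$. Testing with $\hz$, and moving the derivatives onto $\hz$, gives the bound for $e$. The weights vary by bounded factors on unit balls. So we may let $S\to\infty$, and interior elliptic estimates bound $\|u\|_+$.

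For uniqueness let $F=0$, and apply \eqref{product} with $\xi=1-\chi(t/S)$. The second integral is $eI(u)=0$. For $S\ge\sigma^{-2}$ the first is at most $C\int_{t\ge S}\mu^2|u|^2e^{2\omega}$, which tends to $0$. Proposition \ref{coercive} forces $u=0$, and then $e=0$.
\end{proof}

\section{\bf Soliton solutions}

We first make the asymptotic condition precise. On the end of $M$ use the frame $\partial_r,\partial_\theta,r^{-1/2}\partial_i^H$, with lifts taken for $\eta$. An invariant soliton $(G,Y)$ is {\em asymptotic to} \eqref{model} if, for some vector field $V_\infty$ on $N$, the components of
\[
G-(dr^2+\alpha^2\eta^2+rh)\qquad\text{and}\qquad r^{1/2}\bigl(Y-\partial_r-r^{-1}V_\infty^H\bigr)
\]
tend to zero as $r\to\infty$, together with their derivatives in $(\log r,y)$ up to orders $2$ and $1$ respectively. Requiring $Y$ to have unit length at infinity only fixes the scale.

Take $\Lambda=\Lambda_0+6$. The level sets of $t$ have volume $O(\mu^{-n})$. By \eqref{weight} and Proposition \ref{approx}, we can therefore fix $J$ so that $\E'$ and its first derivatives in $(z,\lambda)$ have $\|\cdot\|_-$ norm at most $\sigma^{10}$.

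Since $\mu^{-3}e^{-\omega}\le C\sigma^{-3}$, Sobolev multiplication on unit balls gives
\begin{equation}\label{quad}
\|Q(u)-Q(u')\|_-\le C\sigma^{-3}(\|u\|_++\|u'\|_+)\,\|u-u'\|_+
\end{equation}
whenever $\|u\|_+,\|u'\|_+\le\sigma^2$. Proposition \ref{inverse} and the contraction principle now give a solution of
\begin{equation}\label{nonlinear}
\E'+\D u+Q(u)=e\hz,\qquad I(u)=0,\qquad\|u\|_++\sigma|e|\,\|\hz\|_{L^2}\le C\sigma^{10}.
\end{equation}
It is smooth by elliptic regularity. As $\|\hz\|_{L^2}\ge1$ and $\Lambda\ge9$, we have $|e|\le C\sigma^9$ and
\begin{equation}\label{pointwise}
|\nabla^ju|\le C\sigma^9(1+\sigma^2t)^{-4}\qquad(j\le4).
\end{equation}
By \eqref{deturck}, the pair $\bar G=G+u$, $\bar Y=Y+W(G+u,G)$ satisfies
\[
\E(\bar G,\bar Y)=\bigl(\sigma^4z+e(z,\lambda)\bigr)\hz .
\]

\begin{lemma}\label{lipschitz}
As functions of $(z,\lambda)$, both $e$ and $u|_{\{t\le2\}}\in C^4$ have Lipschitz constant $O(\sigma^7)$. Hence $\sigma^4z+e=0$ has a unique solution $z(\lambda)\in[-1,1]$, with Lipschitz constant $O(\sigma^3)$.
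\end{lemma}

\begin{proof}
Let $\|\cdot\|'_\pm$ be the norms defined with $\Lambda-2$ in place of $\Lambda$. Proposition \ref{inverse} holds for them too. An operator of order at most two with bounded smooth coefficients has norm $O(\sigma^{-2})$ from $\|\cdot\|_+$ to $\|\cdot\|'_-$.

Take solutions $(u_1,e_1)$ and $(u_2,e_2)$ for parameters at a small distance $\epsilon$, and subtract their equations \eqref{nonlinear}. The changes in $\E'$, $\hz$ and the coefficients of $\D$ and $Q$ produce terms of $\|\cdot\|'_-$ norm $O(\sigma^8\epsilon)$. As in \eqref{quad}, $\|Q(u_1)-Q(u_2)\|'_-\le C\sigma^7\|u_1-u_2\|'_+$, and this term can be absorbed.

To restore the constraint $I=0$ for the first parameter, we change $u_1-u_2$ by a multiple of $\hz$ of $\|\cdot\|_+$ norm $O(\sigma^{10}\epsilon)$. Proposition \ref{inverse} then gives
\[
\|u_1-u_2\|'_++\sigma|e_1-e_2|\le C\sigma^8\epsilon .
\]
This proves the first claim. It follows that $z\mapsto-\sigma^{-4}e(z,\lambda)$ is a contraction of $[-1,1]$, which proves the second.
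\end{proof}

With this value of $z$, the pair $(\bar G,\bar Y)$ is a complete steady soliton. It is not Ricci-flat, since its scalar curvature is close to $1$ on the zero section.

For $\sigma^2t\ge1$ we have $\bar G=G^{\rm out}+u$. Proposition \ref{outer}, the estimate \eqref{pointwise} and the convergence of $(\gamma_\tau,V_\tau)$ show that the soliton is asymptotic to \eqref{model} with $\alpha=\ell$.

We next apply Lemma \ref{gradient} to the function $\phi(t)$. On the cigar $(\Delta+\nabla\phi)\phi=1$. On the end, $\Delta t=o(1)$ while $\bar Yt$ and $|\nabla t|$ are $1+o(1)$. So $q\to0$ uniformly on $M$ as $\sigma\to0$, and $|d\phi|\le2$. For fixed $\sigma$ and $r\to\infty$, we have $G^{\rm out}-G_0=O(r^{-\delta})$, and each derivative gains a factor $r^{-1/2}$. Together with \eqref{pointwise} this gives
\[
|\bar Y^\flat-d\phi|=O(r^{-\delta}),\qquad q=O(r^{-1/2-\delta}),\qquad|dq|=O(r^{-1-\delta}).
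\]
Thus $\bar Y$ is a gradient. By Hamilton's identity $R+|\bar Y|^2$ is constant, and its limit at infinity is $1$.

Lastly, the metrics induced on the hypersurfaces $t=\sigma^{-2}s$ can be read off from $G^{\rm cig}$ when $s=0$ and from $\Psi^*G_0$ when $s>0$. The corrections $k$, $v$ and $u$ tend to zero with $\sigma$, together with two $y$-derivatives. We have proved the following.

\begin{thm}\label{ancient}
Let $g(s)$, $s\ge0$, be a noncollapsed ancient Ricci flow of Type I on a closed manifold $N$, or any admissible flow, and let $h$ be its asymptotic shrinker. Let $M$ be any real rank $2$ vector bundle over $N$. For every small $\sigma>0$ there is a complete steady gradient Ricci soliton $(\bar G_\sigma,\bar Y_\sigma)$ on $M$, not Ricci-flat and with $R+|\bar Y_\sigma|^2=1$, such that:
\begin{enumerate}
\item[(i)] it is asymptotic to $dr^2+\alpha^2\eta^2+rh$, where $\alpha=2+O(\sigma^2)$;
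\item[(ii)] based at points of the zero section, $\bar G_\sigma$ converges to the product of the cigar and $\R^n$ as $\sigma\to0$;
\item[(iii)] for each $s\ge0$, the quotient of $\{t=\sigma^{-2}s\}$ by the rotations, with the metric induced by $\sigma^2\bar G_\sigma$, converges in $C^2$ to $(N,g(s))$, up to diffeomorphism. \qed
\end{enumerate}
\end{thm}

\begin{thm}\label{mainthm}
Let $(N,h)$ be a closed Riemannian manifold and $M$ any real rank $2$ vector bundle over $N$. Then $M$ carries a complete steady gradient Ricci soliton asymptotic to $dr^2+\alpha^2\eta^2+rh$, for some $\alpha>0$, if and only if $h$ is a shrinker.
\end{thm}

\begin{proof}
If $h$ is a shrinker, apply Theorem \ref{ancient} to its self-similar flow.

Conversely, let $(G,Y)$ be asymptotic to \eqref{model}. As in \S2, horizontal frame derivatives carry a factor $r^{-1/2}$ and radial ones a factor $r^{-1}$. The horizontal block of $r\,\E(G,Y)$ therefore tends to $h+\Lie_{V_\infty}h-2\ric(h)$, which must vanish. A closed shrinking soliton is gradient by \cite{Per}, so \eqref{shrinker} holds.
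\end{proof}

\section{\bf Families and examples}

We now return to products, the setting of \cite{BDGW}.

\begin{cor}\label{family}
Let $(N_1,h_1),\dots,(N_d,h_d)$ be shrinkers of positive dimension. Every real rank $2$ vector bundle over $N_1\times\dots\times N_d$ carries a continuous $d$-parameter family of pairwise non-homothetic complete steady gradient Ricci solitons, asymptotic to \eqref{model} with $h=\sum h_i$.
\end{cor}

\begin{proof}
For $\lambda\in(0,\infty)^d$, take the product of the self-similar flows whose slices are isometric to $(\lambda_i+s)h_i$. For $\tau\ge2$ it is represented by
\[
\gamma_\tau=\sum_i\frac{\lambda_i+s}{1+s}\,h_i,\qquad V_\tau=-\sum_i\frac{1+s}{\lambda_i+s}\,\nabla^{h_i}f_i .
\]
Over any closed ball of parameters this is a family as in \S2. Fix a small $\sigma$, and let $\bar g_\lambda$ be the metric induced by $\sigma^2\bar G$ on the zero section. As $v=O(\sigma^2)$, Lemma \ref{lipschitz} and \eqref{pointwise} show that $\bar g_\lambda-g_\lambda(0)$ is $O(\sigma^2)$ in $C^2(N)$, with Lipschitz constant $O(\sigma^2)$ in $\lambda$.

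We claim that the isometry class of $\bar g_\lambda$ is a homothety invariant of $\bar G$. The set $\{R>\frac12\}$ is nonempty and lies in $\{t\le2\}$, so $\bar G$ does not split off a line. Hence the soliton potential is unique up to a constant, and the equation $R+|\bar Y|^2=1$ fixes the scale.

On $\{t\le2\}$ the two largest eigenvalues of $\ric$ determine a plane field close to the vertical one. On each fibre, the restriction of $dR$ to these planes is $C^1$-close to $dR_c$, which has a single nondegenerate zero. So it too has exactly one zero, and by invariance this is the centre. We have characterised the zero section intrinsically within $\{R>\frac12\}$, which proves the claim.

For a metric on $N$, let $\mathcal I_k$ be the average of $\tr(\ric^{2k})$, $k=1,\dots,d$. Then $\mathcal I_k(g_\lambda(0))=\sum_iA_{ik}\lambda_i^{-2k}$ with $A_{ik}>0$. The Jacobian determinant of this map is a sum of distinct monomials with nonzero coefficients. So the map is bi-Lipschitz on some closed ball. For small $\sigma$, the map $\lambda\mapsto\mathcal I(\bar g_\lambda)$ is still injective on that ball.
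\end{proof}

\begin{rmk}
The shrinkers of Koiso \cite{Ko} and Cao \cite{Cao} on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and of Wang and Zhu \cite{WZh} on $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, give six-dimensional steady solitons with non-Einstein cross-section. More generally, \cite{WZh} and Theorem \ref{mainthm} produce steady solitons on every complex line bundle over every toric Fano manifold.

The freedom in the bundle matters for Einstein bases as well. Over a cubic surface the Euler class may be any element of $H^2\cong\mathbb Z^7$, whereas \cite{St}, \cite{Ap} and \cite{Wi2} require a multiple of $c_1$.
\end{rmk}

\begin{rmk}
Kr\"oncke \cite{Kr} showed that a nontrivial ancient flow emerges from each shrinker which is not a local maximum of Perelman's entropy. Such flows may converge to the shrinker only like a negative power of $\tau$, as happens on $\mathbb{CP}^2$ \cite{Li}. Theorem \ref{ancient} covers them too, since Lemma \ref{parabolic} uses no rate of convergence.
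\end{rmk}

\begin{thebibliography}{ESSTT}

\bibitem[Ap]{Ap} A. Appleton, {\em A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.
\bibitem[BM]{BM} O. Biquard and H. Macbeth, {\em Steady K\"ahler--Ricci solitons on crepant resolutions of finite quotients of $\mathbb C^n$}, arXiv:1711.02019.
\bibitem[Br]{Br} S. Brendle, {\em Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math., {\bf 194}, (2013), 731--764.
\bibitem[BDGW]{BDGW} M. Buzano, A. S. Dancer, M. Gallaugher and M. Wang, {\em A family of steady Ricci solitons and Ricci-flat metrics}, arXiv:1309.6140.
\bibitem[CT]{CT} E. Cabezas-Rivas and P. M. Topping, {\em The canonical shrinking soliton associated to a Ricci flow}, arXiv:0807.4181.
\bibitem[Cao]{Cao} H.-D. Cao, {\em Existence of gradient K\"ahler--Ricci solitons}, Elliptic and Parabolic Methods in Geometry, A. K. Peters, (1996), 1--16.
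\bibitem[CMZ]{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, {\em On Ricci flows with closed and smooth tangent flows}, arXiv:2109.14763.
\bibitem[Chi]{Chi} H. Chi, {\em Infinitely many non-collapsed steady Ricci solitons on complex line bundles}, arXiv:2412.16907.
\bibitem[CD]{CD} R. J. Conlon and A. Deruelle, {\em Steady gradient K\"ahler--Ricci solitons on crepant resolutions of Calabi--Yau cones}, arXiv:2006.03100.
\bibitem[DW]{DW} A. Dancer and M. Wang, {\em On Ricci solitons of cohomogeneity one}, Ann. Glob. Anal. Geom., {\bf 39}, (2011), 259--292.
\bibitem[DeT]{DeT} D. DeTurck, {\em Deforming metrics in the direction of their Ricci tensors}, J. Diff. Geom., {\bf 18}, (1983), 157--162.
\bibitem[ESSTT]{ESSTT} R. Emparan, T. Shiromizu, R. Suzuki, K. Tanabe and T. Tanaka, {\em Effective theory of black holes in the $1/D$ expansion}, JHEP, {\bf 06}, (2015), 159.
\bibitem[ES]{ES} R. Emparan and R. Suzuki, {\em Topology-changing horizons at large $D$ as Ricci flows}, arXiv:1905.01062.
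\bibitem[Fi]{Fi} J. Fine, {\em Constant scalar curvature K\"ahler metrics on fibred complex surfaces}, J. Diff. Geom., {\bf 68}, (2004), 397--432.
\bibitem[Ha]{Ha} R. S. Hamilton, {\em The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, (1995), 7--136.
\bibitem[Il]{Il} T. Ilmanen, {\em Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc., {\bf 108}, (1994).
\bibitem[Iv]{Iv} T. Ivey, {\em New examples of complete Ricci solitons}, Proc. AMS, {\bf 122}, (1994), 241--245.
\bibitem[Ko]{Ko} N. Koiso, {\em On rotationally symmetric Hamilton's equation for K\"ahler--Einstein metrics}, Adv. Studies Pure Math., {\bf 18-I}, (1990), 327--337.
\bibitem[Kr]{Kr} K. Kr\"oncke, {\em Stability and instability of Ricci solitons}, Calc. Var. PDE, {\bf 53}, (2015), 265--287.
\bibitem[Lai]{Lai} Y. Lai, {\em A family of 3d steady gradient solitons that are flying wings}, arXiv:2010.07272.
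\bibitem[Li]{Li} Y. Li, {\em Parametrization of ancient Ricci flows with smooth compact tangent shrinkers}, arXiv:2610.30939.
\bibitem[PR]{PR} F. Pacard and M. Ritor\'e, {\em From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Diff. Geom., {\bf 64}, (2003), 359--423.
\bibitem[Per]{Per} G. Perelman, {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math.DG/0211159.
\bibitem[St]{St} M. Stolarski, {\em Steady Ricci solitons on complex line bundles}, arXiv:1511.04087.
\bibitem[SW]{SW} S. Sun and Y. Wang, {\em On the K\"ahler--Ricci flow near a K\"ahler--Einstein metric}, J. reine angew. Math., {\bf 699}, (2015), 143--158.
\bibitem[WZh]{WZh} X.-J. Wang and X. Zhu, {\em K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math., {\bf 188}, (2004), 87--103.
\bibitem[Wi1]{Wi1} M. Wink, {\em Cohomogeneity one Ricci solitons from Hopf fibrations}, arXiv:1706.09712.
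\bibitem[Wi2]{Wi2} M. Wink, {\em Complete Ricci solitons via estimates on the soliton potential}, arXiv:1710.11108.

\end{thebibliography}
\end{document}
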